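\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prb}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sect}{\operatorname{Sect}}

\begin{document}

\title[Blow-up of wave maps into negatively curved manifolds]{On the blow-up problem for wave maps into negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth wave maps from $\rr^{1+d}$ into a closed manifold of negative sectional curvature can become singular in finite time in every space dimension $d\geq3$. The curvature of the target can be pinched arbitrarily close to $-1$. The range of $d$ is sharp, and earlier examples required $d\geq7$. The proof combines a singular wave map whose Lagrangian vanishes identically with a gluing and periodization procedure for the target. By a separate argument we prove that, in high dimensions, blow-up occurs even when the target is real hyperbolic space.
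\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(N,h)$ be a complete Riemannian manifold of dimension $n$, and let $\rr^{1+d}$ be Minkowski space, with coordinates $(t,x)$ and metric $\eta=dt^2-|dx|^2$. The Lagrangian of a smooth map $u$ from an open subset of $\rr^{1+d}$ to $N$ is the function
\[
\mathcal L(u)=\eta^{ab}h(\partial_au,\partial_bu)=|\partial_tu|^2-\sum_{i=1}^d|\partial_iu|^2.
\]
One says that $u$ is a \emph{wave map} if it is stationary for $\int\mathcal L(u)$ under compactly supported variations. This amounts to the vanishing of the tension field $\tau(u)=\eta^{ab}\nabla_a\partial_bu$ or, in local coordinates on $N$, to the system
\begin{equation}\label{wm}
\Box u^A+\eta^{ab}\,\Gamma^A_{BC}(u)\,\partial_au^B\partial_bu^C=0,\qquad \Box=\partial_t^2-\Delta.
\end{equation}
We call Cauchy data $(u_0,u_1)=(u,\partial_tu)|_{t=0}$ \emph{admissible} if they are smooth and, outside a compact set, $u_0$ is constant and $u_1=0$. We say that \emph{wave maps into $N$ blow up in dimension $d$} if, for some admissible data, \eqref{wm} has no smooth solution on $[0,\infty)\times\rr^d$.

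For harmonic maps and their heat flow, non-positive curvature of the target prevents singularities in all dimensions; this goes back to J.~Eells and J.~Sampson, \cite{ES}. For wave maps the same is true when $d\leq2$. If $d=1$ there is no blow-up for any complete target, \cite{Gu}. In the energy critical dimension $d=2$, global regularity was proved by J.~Krieger and W.~Schlag for the hyperbolic plane, \cite{KS}, and by T.~Tao for all hyperbolic spaces $\hh^n$, \cite{Tao-WM}. J.~Sterbenz and D.~Tataru, \cite{ST}, proved it for every closed target which receives no non-constant harmonic map of finite energy from $\rr^2$, hence for all closed manifolds with $\sect\leq0$. We refer to \cite{SS,Ta} for background. This paper is concerned with the supercritical dimensions.

\begin{prb}\label{problem}
Let $d\geq3$, and let $N$ be a closed manifold of negative sectional curvature. Do all admissible data on $\rr^d$ give rise to a global smooth wave map into $N$? Is this true at least when $N$ has constant curvature?
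\end{prb}

The first singular wave maps were found by J.~Shatah, \cite{Sh}. They are self-similar, that is, of the form $U(x/t)$, and map $\rr^{1+3}$ to the round $3$-sphere; see also \cite{STZ}. Later T.~Cazenave, J.~Shatah and A.~S.~Tahvildar-Zadeh, \cite{CST}, discovered that for $d\geq7$ self-similar blow-up takes place for suitable rotationally symmetric targets of negative curvature. R.~Donninger and I.~Glogi\'c, \cite{DG}, gave explicit examples of this kind for $d\geq8$ and studied their stability. All these negatively curved targets have variable curvature. As far as we know, the first question in Problem~\ref{problem} has remained open for $3\leq d\leq6$, and the second one for every $d\geq3$, whether or not $N$ is required to be compact. In the physical dimension $d=3$ there is a basic difficulty: a negatively curved target admits no non-constant smooth self-similar solution; see Remark~\ref{rem_ss}.

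Our main result answers the first question in the negative in all dimensions.

\begin{thm}\label{th_pinched}
Let $n\geq5$ and $\varepsilon>0$. Every closed hyperbolic $n$-manifold has a finite cover $N$ carrying a smooth metric $h$ with
\[
-1-\varepsilon\leq\sect_h\leq-1+\varepsilon
\]
such that wave maps into $(N,h)$ blow up in every dimension $d\geq3$.

More precisely, for $d=3$ there are $t_*>0$ and a smooth wave map
\[
u:\big([0,t_*]\times\rr^3\big)\setminus\{(t_*,0)\}\to(N,h)
\]
with admissible data, which has no limit at $(t_*,0)$ and, near this point, satisfies
\[
C^{-1}\leq(t_*-t+|x|)\sum_{a=0}^3|\partial_au|\leq C
\]
for some constant $C>0$.
\end{thm}

Closed hyperbolic manifolds exist in all dimensions, \cite{Bo}. Together with \cite{Gu,ST}, Theorem~\ref{th_pinched} therefore shows that negative curvature of a closed target guarantees global regularity if and only if $d\leq2$.

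The target is built by the method that S.~Pigola and G.~Veronelli introduced in \cite{PV} for the $p$-harmonic Dirichlet problem. They glue a hyperbolic end to the portion of a Cartan--Hadamard manifold which is visited by the solution, and then repeat this portion periodically by means of a lattice with a large fundamental domain. They also suggest that the construction should apply to other functionals. In \cite{PV} it carries an existence theorem from closed targets to open ones. Here it carries a singular solution from a local model to a closed target. Our local model is not rotationally symmetric, so for the gluing we use the slow warping of F.~T.~Farrell and L.~E.~Jones, \cite{FJ}.

The second question in Problem~\ref{problem} leaves no freedom to design the target. We answer it in high dimensions.

\begin{thm}\label{th_hyperbolic}
There are integers $d_0$ and $n_0$ such that, for all $d\geq d_0$ and $n\geq n_0$, wave maps into $\hh^n$ blow up in dimension $d$. The same holds for every complete hyperbolic $n$-manifold, and in particular for the closed ones.
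\end{thm}

We do not decide the case of constant curvature in low dimensions, such as that of maps $\rr^{1+3}\to\hh^2$, and we make no claim about the stability of our solutions.

\section{Plan of the proofs}

We shall use two standard facts about \eqref{wm}; see \cite{SS}.
\begin{enumerate}
\item[(W1)] For admissible data there is a smooth solution on $[0,t_0]\times\rr^d$, for some $t_0>0$, which is constant for large $|x|$.
\item[(W2)] Two smooth wave maps on a truncated cone $\{0\leq t\leq t_1,\ |x-x_0|\leq r_0-t\}$, $t_1\leq r_0$, coincide if their Cauchy data agree on its base.
\end{enumerate}
Because of (W2), it is enough to find a singular solution near a light cone. It is convenient to reverse time, so that the singularity is approached as $t\downarrow0$.

\begin{lemma}\label{lem_cone}
Let $\lambda>1$, and let $w$ be a smooth wave map from $\{|x|<\lambda t\}\subset\rr^{1+d}$ to $N$. Assume that the restriction of $w$ to $\{t>0,\ |x|\leq t\}$ has no limit at the origin. Then wave maps into $N$ blow up in every dimension $d'\geq d$.
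\end{lemma}

\begin{proof}
The assumptions persist if we add space variables on which $w$ does not depend. Thus we can take $d'=d$. Let $\chi:\rr^d\to[0,1]$ be smooth, equal to $1$ on the closed unit ball and compactly supported in $\{|x|<\lambda\}$. The data
\[
u_0(x)=w(1,\chi(x)x),\qquad u_1(x)=-\chi(x)\,(\partial_tw)(1,\chi(x)x)
\]
are admissible. By (W2), a global smooth solution would agree with $w(1-t,x)$ for $0\leq t<1$ and $|x|\leq1-t$. This contradicts its continuity at $(1,0)$.
\end{proof}

Theorem~\ref{th_pinched} rests on the following observation, which has no useful elliptic counterpart. Recall that a submanifold $Y\subset N$ is totally umbilical if its second fundamental form is $\mathrm{II}(\cdot,\cdot)=h(\cdot,\cdot)\vec H$ for some normal field $\vec H$.

\begin{lemma}\label{lem_umbilic}
Let $\iota:Y\to N$ be the inclusion of a totally umbilical submanifold, endowed with the induced metric. If $v$ is a wave map into $Y$ and $\mathcal L(v)\equiv0$, then $\iota\circ v$ is a wave map into $N$.
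\end{lemma}

\begin{proof}
The chain rule gives
\[
\tau(\iota\circ v)=d\iota(\tau(v))+\eta^{ab}\,\mathrm{II}(\partial_av,\partial_bv)=d\iota(\tau(v))+\mathcal L(v)\vec H=0.\qedhere
\]
\end{proof}

In Section~\ref{sec_null} we construct a singular wave map with vanishing Lagrangian into a compact $4$-manifold with boundary, on whose curvature we impose no condition. In Section~\ref{sec_gluing} we show that any metric on a sphere is, up to scaling, that of a totally umbilical hypersurface in a closed manifold with almost constant negative curvature. Section~\ref{sec_ode} is independent of the previous two and provides the solution needed for Theorem~\ref{th_hyperbolic}. Both theorems are deduced in Section~\ref{sec_main}.

\section{A singular wave map with vanishing Lagrangian}\label{sec_null}

In this section $d=3$. We first prescribe the stress-energy tensor and afterwards recover the target from it. This order of construction was used by Tao, \cite{Tao-NLW}, to obtain discretely self-similar blow-up for defocusing semilinear wave systems. The new requirement here is that the tensor be trace-free. Put
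\[
\Omega=\{(t,x)\in\rr^{1+3}:t>-|x|\}.
\]

\begin{proposition}\label{prop_tensor}
There is a smooth field $T=(T^{ab})$ of symmetric, positive definite $4\times4$ matrices on $\Omega$, homogeneous of degree $-2$, such that
\begin{equation}\label{cons}
\eta_{ab}T^{ab}=0,\qquad\partial_aT^{ab}=0.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. An explicit solution near the light cone.} For $t>0$, set $\rho=|x|/t$ and
\[
T_0^{00}=\frac1{t^2},\qquad T_0^{0i}=\frac{2x^i}{3t^3},\qquad
T_0^{ij}=\Big(\frac1{3t^2}-\frac{|x|^2}{5t^4}\Big)\delta^{ij}+\frac{3x^ix^j}{5t^4}.
\]
Then $\sum_iT_0^{ii}=T_0^{00}$, and
\[
\partial_aT_0^{a0}=-\frac2{t^3}+\frac2{t^3}=0,\qquad
\partial_aT_0^{aj}=\Big(-2-\frac25+\frac{12}5\Big)\frac{x^j}{t^4}=0.
\]
So $T_0$ satisfies \eqref{cons}. At a point with $x=(|x|,0,0)$, the matrix $t^2T_0$ is block diagonal, with blocks
\[
\begin{pmatrix}1&\frac23\rho\\[2pt] \frac23\rho&\frac13+\frac25\rho^2\end{pmatrix}
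\qquad\text{and}\qquad\Big(\frac13-\frac{\rho^2}5\Big)I_2.
\]
The first block has determinant $\frac13-\frac2{45}\rho^2$. By rotational symmetry, $T_0$ is positive definite wherever $\rho^2<5/3$, and in particular for $\rho\leq5/4$.

\smallskip
\textbf{Step 2. Cutting off.} Let $\chi=\chi(\rho)$ be smooth and non-increasing, with $\chi=1$ for $\rho\leq11/10$ and $\chi=0$ for $\rho\geq6/5$. Extend $\chi$ and $\chi T_0$ by zero to $\Omega$. We have
\[
\partial_a(\chi T_0^{ab})=\frac{|\chi'(\rho)|}{t}\,U^b,\qquad\text{where }U^b=T_0^{ab}\nu_a,\quad\nu=\rho\,dt-d|x|.
\]
For $1<\rho<5/4$ the vector $U$ is timelike and future directed. Indeed, at such a point there is a time-oriented Lorentz frame in which $\nu$ is a positive multiple of $dt$. In this frame $U$ is a positive multiple of $(T_0^{00},T_0^{0i})$. Moreover $T_0$ is still positive definite and trace-free, so that
\[
\sum_i(T_0^{0i})^2<T_0^{00}\sum_iT_0^{ii}=(T_0^{00})^2.
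\]

\smallskip
\textbf{Step 3. Removing the error along light rays.} For $\vartheta\in\sss^2$ let $e_\vartheta=(1,\vartheta)$. For any future directed timelike vector $U$, a one-dimensional integration gives $\int_{\sss^2}\eta(U,e_\vartheta)^{-2}d\vartheta=4\pi/\eta(U,U)$. Differentiating in $U$ we get
\[
\int_{\sss^2}\frac{e_\vartheta}{\eta(U,e_\vartheta)^3}\,d\vartheta=\frac{4\pi U}{\eta(U,U)^2}.
\]
Write $z=(t,x)$ and define
\[
f(z,\vartheta)=\frac{|\chi'(\rho)|}{t}\,\frac{\eta(U,U)^2}{4\pi\,\eta(U,e_\vartheta)^3}
\]
where $t>0$ and $11/10\leq\rho\leq6/5$, and $f=0$ elsewhere. Then $f$ is smooth and non-negative on $\Omega\times\sss^2$, it is homogeneous of degree $-3$ in $z$, and
\[
\int_{\sss^2}f\,e^b_\vartheta\,d\vartheta=\partial_a(\chi T_0^{ab}).
\]
If $z\in\Omega$, the ray $z+\sigma e_\vartheta$, $\sigma\geq0$, stays in $\Omega$. It can meet the support of $f(\cdot,\vartheta)$ only when $|x|+\sigma\geq\frac{11}{10}(t+\sigma)$, that is, when $\sigma\leq10|x|-11t$. Therefore
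\[
F(z,\vartheta)=\int_0^\infty f(z+\sigma e_\vartheta,\vartheta)\,d\sigma
\]
is smooth, non-negative and homogeneous of degree $-2$ in $z$, and $e_\vartheta^a\partial_aF=-f$. Since the vectors $e_\vartheta$ are null, it follows that
\[
T^{ab}=\chi T_0^{ab}+\int_{\sss^2}F\,e_\vartheta^ae_\vartheta^b\,d\vartheta
\]
satisfies \eqref{cons}.

Both summands are positive semidefinite, and the first one is positive definite where $\chi>0$. Suppose that $\chi$ vanishes at $z$. Along each of the above rays $\rho\to1$, so $\chi$ passes from $0$ to $1$ and $f$ is positive somewhere. Hence $F(z,\vartheta)>0$ for all $\vartheta$. As the $e_\vartheta$ span $\rr^4$, the second summand is positive definite at $z$.
\end{proof}

Let $K=\{t\geq-|x|/2\}\setminus\{0\}\subset\Omega$, and let $Q$ be the quotient of $K$ by the group generated by $z\mapsto2z$. Since $K$ meets the Euclidean unit sphere in a closed cap, $Q$ is diffeomorphic to $\sss^1\times\mathbb D^3$, where $\mathbb D^3$ is the closed $3$-disc.

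\begin{proposition}\label{prop_null}
There is a Riemannian metric $G$ on $Q$ for which the projection $\pi:\operatorname{int}K\to(Q,G)$ is a wave map with $\mathcal L(\pi)\equiv0$.
\end{proposition}

\begin{proof}
Set $G_{ab}=\eta_{ac}\eta_{be}T^{ce}$. This is a Riemannian metric on $\Omega$. Its components are homogeneous of degree $-2$, so it is invariant under dilations and descends to $Q$. Locally $\pi$ is the identity map $(\Omega,\eta)\to(\Omega,G)$. Thus $\mathcal L(\pi)=\eta^{ab}G_{ab}=0$, and the tension field is $\tau^e=\eta^{ab}\Gamma^e_{ab}$, where $\Gamma^e_{ab}$ are the Christoffel symbols of $G$. By \eqref{cons},
\[
G_{ce}\tau^e=\eta^{ab}\partial_aG_{bc}-\tfrac12\,\partial_c(\eta^{ab}G_{ab})=0.\qedhere
\]
\end{proof}

The last identity is the conservation law for the stress-energy tensor, \cite{BE}. For a local diffeomorphism it is equivalent to \eqref{wm}.

\begin{remark}\label{rem_ss}
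The map $\pi$ is invariant only under a discrete group of dilations. A classical argument (cf.\ \cite{STZ}) shows that full invariance is impossible for our purposes. Suppose that $\sect_N\leq0$, and that $U(x/t)$ is a wave map with $U$ smooth on the closed unit ball of $\rr^3$. Then
\[
(\delta^{ij}-y^iy^j)\nabla_i\partial_jU-2y^i\partial_iU=0.
\]
For $|y|=1$ this says that $U|_{\sss^2}$ is harmonic. Lift $U$ to the universal cover of $N$, where squared distance functions are strictly convex. The maximum principle shows first that $U|_{\sss^2}$ is a constant $o$, and then that $\operatorname{dist}^2(U,o)$ vanishes on the whole ball.
\end{remark}

\section{Umbilical spheres in closed manifolds with pinched curvature}\label{sec_gluing}

We use polar coordinates on $\rr^n$, $n\geq3$. The hyperbolic metric is $h_0=dr^2+\sinh^2(r)\,\gamma_0$, where $\gamma_0$ is the round metric of $\sss^{n-1}$. We write $B_R=\{r<R\}$.

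\subsection{Gluing a hyperbolic core and a hyperbolic end}
The next lemma is the warping deformation of \cite{FJ}, performed twice. We include the short computation.

\begin{lemma}\label{lem_gluing}
Let $\gamma$ be any Riemannian metric on $\sss^{n-1}$, and let $\varepsilon>0$. For all sufficiently large $R$ there is a smooth metric $h$ on $\rr^n$ such that:
\begin{enumerate}
\item[(i)] $h=h_0$ for $r\leq R$ and for $r\geq5R$;
\item[(ii)] $h=dr^2+\sinh^2(r)\,\gamma$ for $2R\leq r\leq4R$;
\item[(iii)] $|\sect_h+1|\leq\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $\beta:\rr\to[0,1]$ which equals $1$ on $[2,4]$ and vanishes outside $(1,5)$. Let
\[
\gamma_\sigma=(1-\beta(\sigma))\gamma_0+\beta(\sigma)\gamma,\qquad h=dr^2+\sinh^2(r)\,\gamma_{r/R}.
\]
Only (iii) has to be checked, and only for $R\leq r\leq5R$. Norms are taken with respect to $h$, and the implied constants depend only on $\gamma$ and $\beta$.

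The shape operator of the level sets of $r$ is
\[
\mathcal S=\coth(r)\,I+R^{-1}E_{r/R},\qquad E_\sigma=\tfrac12\gamma_\sigma^{-1}\partial_\sigma\gamma_\sigma.
\]
By the Riccati equation, the radial curvature operator is
\[
-(\partial_r\mathcal S+\mathcal S^2)=-I+O(R^{-1}).
\]
By the Codazzi equation, the curvature components with exactly one radial entry are controlled by the covariant derivative of $\mathcal S$ along the level sets. This is $O(R^{-1}/\sinh r)$. Finally, the level sets have intrinsic curvature $O(1/\sinh^2r)$, and $\mathcal S=I+O(R^{-1})$. By the Gauss equation, the tangential components are those of constant curvature $-1$, up to $O(R^{-1})$.

Thus the full curvature tensor differs by $O(R^{-1})$ from that of constant curvature $-1$, which gives (iii).
\end{proof}

\subsection{Periodization}
We now close up the target as in \cite{PV}.

\begin{theorem}\label{th_closed}
Let $\gamma$ be any Riemannian metric on $\sss^{n-1}$, and let $\varepsilon>0$. Every closed hyperbolic $n$-manifold has a finite cover $N$ with a metric $h$ such that $|\sect_h+1|\leq\varepsilon$ and, for some $\lambda>0$, $(N,h)$ contains a totally umbilical hypersurface isometric to $(\sss^{n-1},\lambda^2\gamma)$. This hypersurface lies in an open subset of $N$ diffeomorphic to a ball.
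\end{theorem}

\begin{proof}
Take $R$ and $h$ from Lemma~\ref{lem_gluing}, and write the given manifold as $\hh^n/\Gamma_0$. Only finitely many non-trivial elements of $\Gamma_0$ move the origin by at most $12R$. By Malcev's theorem, \cite{Ma}, finitely generated linear groups are residually finite. Hence some subgroup $\Gamma$ of finite index in $\Gamma_0$ contains none of these elements.

The $\Gamma$-translates of $B_{6R}$ are pairwise disjoint. On each of them we replace $h_0$ by the corresponding translate of $h$. By (i) we obtain a smooth $\Gamma$-invariant metric. It descends to $N=\hh^n/\Gamma$, satisfies (iii), and makes $(B_{6R},h)$ an open subset of $N$. By (ii), the sphere $\{r=3R\}$ has shape operator $\coth(3R)I$ and induced metric $\sinh^2(3R)\,\gamma$.
\end{proof}

\section{Rotating self-similar wave maps into hyperbolic space}\label{sec_ode}

We look for solutions which are invariant under dilations up to a rotation of the target. Their profile is a power series. In high dimensions the linear equation has an approximate solution with an exponentially small error, and we shall cancel this error by the cubic part of the nonlinearity. That a weak interaction can cause blow-up when the dimension is large was shown, for other systems and by a different method, in \cite{Tao-HD}.

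\subsection{The equation for the profile}
View $\hh^n$ as the hyperboloid $\{X_0^2-|X'|^2=1,\ X_0>0\}$, and let $w=X'/X_0$ be the Klein coordinate. Then $|w|<1$ and $X_0=e^{\psi/2}$, where $\psi=-\log(1-|w|^2)$. A map $X$ into $\hh^n$ is a wave map if and only if $\Box X$ is proportional to $X$. This means that $\Box(X_0w)=w\,\Box X_0$, or
\begin{equation}\label{klein}
\Box w+\partial_t\psi\,\partial_tw-\nabla\psi\cdot\nabla w=0.
\end{equation}

Let $s$ be a large integer, let $\omega\in[2,4]$, and set
\[
k=6s,\qquad J=9s,\qquad d=s^3,\qquad\alpha=\frac{32s}d,\qquad\kappa=k+\ii\omega.
\]
Throughout the section, the constants $C$ and those implied by $O(\cdot)$ are absolute.

The sum of the squares of an orthonormal basis of spherical harmonics of degree $k$ is constant on $\sss^{d-1}$. Hence there is a map $P:\rr^d\to\rr^M$, whose components are homogeneous harmonic polynomials of degree $k$, such that $|P(x)|^2=(\alpha|x|^2)^k$. We take $n=2M$ and
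\begin{equation}\label{ansatz}
w(t,x)=t^{-\kappa}A(\zeta)P(x)\in\cc^M=\rr^{n},\qquad\zeta=\frac{\alpha|x|^2}{t^2},
\end{equation}
where $t>0$ and $A(\zeta)=\sum_{j\geq0}a_j\zeta^j$ has complex coefficients. Writing $\bar A=\sum\bar a_j\zeta^j$, we have
\[
|w|^2=W:=\zeta^kA\bar A,\qquad\psi=-\log(1-W).
\]
Since $\Delta(|x|^{2j+2}P)=(2j+2)(d+2k+2j)|x|^{2j}P$, we find $\Box w=t^{-\kappa-2}(LA)P$, where
\[
LA=\sum_{j\geq0}(p_ja_j-m_ja_{j+1})\zeta^j,
\]
\[
p_j=(\kappa+2j)(\kappa+2j+1),\qquad m_j=64s(j+1)\Big(1+\frac{2k+2j}d\Big).
\]
Next, $\psi$ is radial in $x$. With $r=|x|$ and a prime denoting $d/d\zeta$,
\[
t\,\partial_t\psi=-2\zeta\psi',\qquad r\,\partial_r\psi=2\zeta\psi',
\]
\[
t\,\partial_tw=-t^{-\kappa}(\kappa A+2\zeta A')P,\qquad r\,\partial_rw=t^{-\kappa}(kA+2\zeta A')P.
\]
Therefore \eqref{klein} holds as soon as
\begin{equation}\label{ode}
LA+\cN(A)=0,
\end{equation}
where
\begin{equation}\label{nonlin}
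\cN(A)=2\psi'\,\big[\zeta(\kappa A+2\zeta A')-\alpha(kA+2\zeta A')\big].
\end{equation}

Let $\cA_0$ and $\cA_1$ be the Banach algebras of power series with norms
\[
\|A\|_0=\sum_j|a_j|,\qquad\|A\|_1=\sum_j(1+j)|a_j|.
\]
Their elements are holomorphic for $|\zeta|<1$. The rest of the section is devoted to the following result.

\begin{proposition}\label{prop_profile}
For every sufficiently large $s$ there are $\omega\in[2,4]$ and a non-zero $A\in\cA_1$, with $\|W\|_1\leq1/2$, which solves \eqref{ode} for $|\zeta|<1$.
\end{proposition}

\subsection{The linear operator}
Put $\mu_j=p_j/m_j$, and define non-zero numbers $\ell_j$, $j\geq0$, by
\[
\ell_s=1,\qquad\ell_{j+1}=\mu_j\ell_j.
\]
The next lemma says that $|\ell_j|$ has a peak near $j=s$ and a deep valley near $j=J$.

\begin{lemma}\label{lem_ell}
For large $s$ the following hold.
\begin{enumerate}
\item[(a)] $|\ell_j|\leq C|\ell_l|$ in each of the cases $j\leq l\leq s$, \ $s\leq l\leq j\leq J$, \ $J\leq j\leq l$.
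\item[(b)] For each $\delta\in(0,1)$ there are $C_\delta,c_\delta>0$, depending only on $\delta$, such that $|\ell_j|\leq C_\delta e^{-c_\delta s}$ whenever $j\leq J$ and $|j-s|\geq\delta s$.
\item[(c)] $\arg\mu_j=\omega/(3s+j)+O(s^{-2})$. In particular $\ell_J=|\ell_J|e^{\ii\Theta(\omega)}$, where $\Theta$ is continuous and $\Theta(\omega)=\omega\log3+O(s^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\leq j\leq33s$ we have
\begin{equation}\label{mu}
|\mu_j|=g\Big(\frac{j+1}s\Big)\big(1+O(s^{-1})\big),
\end{equation}
where
\[
g(y)=\frac{(3+y)^2}{16y}=1+\frac{(y-1)(y-9)}{16y}.
\]
For $j\geq33s$, the inequalities $|p_j|\geq4(j+1)^2$ and $2k+2j\leq3(j+1)$ give
\[
|\mu_j|^{-1}\leq\frac{16}{33}+\frac{48s}d<1.
\]
A product of $O(s)$ factors of the form $1+O(s^{-1})$ is bounded above and away from zero. Since $g\geq1$ on $(0,1]\cup[9,\infty)$ and $g\leq1$ on $[1,9]$, we get (a).

In case (b), and for $s$ large in terms of $\delta$, at least $\delta s/3$ of the factors which connect $\ell_j$ to $\ell_s$ correspond to values of $y$ with $\delta/2\leq|y-1|\leq\delta$. There $|\log g|$ has a positive lower bound, and (b) follows.

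Finally,
\[
\arg\mu_j=\arctan\frac\omega{k+2j}+\arctan\frac\omega{k+2j+1}.
\]
This gives (c), with $\Theta=\sum_{j=s}^{J-1}\arg\mu_j$.
\end{proof}

The polynomial $\phi=\sum_{j=0}^J\ell_j\zeta^j$ is our approximate solution. It satisfies
\begin{equation}\label{phi}
L\phi=p_J\ell_J\,\zeta^J,\qquad\|\phi\|_1\leq Cs^2,
\end{equation}
and $\ell_J$ is exponentially small by (b). We can invert $L$ up to a multiple of the same monomial.

\begin{lemma}\label{lem_inverse}
There is a linear map $S:\cA_0\to\cA_1$ such that, for $f=\sum f_l\zeta^l\in\cA_0$,
\begin{equation}\label{inverse}
LSf=f-p_J\Lambda(f)\,\zeta^J,\qquad\text{where }\Lambda(f)=\sum_{l\geq s}\frac{\ell_J}{\ell_l}\,\frac{f_l}{p_l}.
\end{equation}
Moreover $\|Sf\|_1\leq C\|f\|_0$ and $|\Lambda(f)|\leq Cs^{-2}\|f\|_0$. Both $Sf$ and $\Lambda(f)$ are jointly continuous in $(\omega,f)$.
\end{lemma}

\begin{proof}
Let $\tilde f_l=f_l/(p_l\ell_l)$, and define $Sf=\sum_j\ell_jb_j\zeta^j$ by
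\[
b_j=\begin{cases}
\ \ \sum_{l=j}^{s-1}\tilde f_l&\text{if }j<s,\\[2pt]
-\sum_{l=s}^{j-1}\tilde f_l&\text{if }s\leq j\leq J,\\[2pt]
\ \ \sum_{l\geq j}\tilde f_l&\text{if }j>J.
\end{cases}
\]
The $j$-th coefficient of $LSf$ is $p_j\ell_j(b_j-b_{j+1})$. We have $b_j-b_{j+1}=\tilde f_j$ for $j\neq J$, while $b_J-b_{J+1}=\tilde f_J-\sum_{l\geq s}\tilde f_l$. This is \eqref{inverse}.

The coefficient $f_l$ enters $\ell_jb_j$ only if $j\leq\max(l,J)$ and $(j,l)$ is as in Lemma~\ref{lem_ell}(a). It then carries a factor of modulus at most $C/|p_l|$. Since $|p_l|\geq(6s+2l)^2$, all the sums converge and
\[
\|Sf\|_1\leq C\sum_l\frac{(1+\max(l,J))^2}{(6s+2l)^2}\,|f_l|\leq C\|f\|_0.
\]
Similarly $|\ell_J/\ell_l|\leq C$ for all $l\geq s$, which gives the bound on $\Lambda$. Continuity in $\omega$ is clear when $f$ is a polynomial. The general statement follows from density and the uniform bounds.
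\end{proof}

\subsection{The cubic term}
Let $\cN_3(A)$ be given by \eqref{nonlin} with $W$ in place of $\psi$. The parameters were chosen so that $k+3s=J$. Thus $\cN_3$ sends the peak of the sequence $\ell_j$ to its valley, where the weights of $\Lambda$ are largest.

\begin{lemma}\label{lem_cubic}
For large $s$ and all $\omega\in[2,4]$, the number $\Xi=\Lambda(\cN_3(\phi))$ satisfies $|\Xi|\geq1/5$ and $|\arg\Xi|\leq1/5$.
\end{lemma}

\begin{proof}
For $\mathbf j=(j_1,j_2,j_3)\in\{0,\dots,J\}^3$ put $l=k+j_1+j_2+j_3\in[6s,33s]$ and
\[
\xi_{\mathbf j}=\frac{2(k+j_1+j_2)(\kappa+2j_3)}{p_l}\;\ell_{j_1}\bar\ell_{j_2}\ell_{j_3}\,\frac{\ell_J}{\ell_l}.
\]
The first summand in the bracket of \eqref{nonlin} contributes $\sum\xi_{\mathbf j}$ to $\Xi$. The second one contributes the same sum with each term multiplied by
\[
-\alpha\,\frac{k+2j_3}{\kappa+2j_3}\,\frac{p_l}{p_{l-1}}\,\mu_{l-1},
\]
which is $O(s^{-2})$ by \eqref{mu}. Hence
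\[
\Xi=\sum_{\mathbf j}\xi_{\mathbf j}\big(1+O(s^{-2})\big).
\]

Call $\mathbf j$ central if its three entries differ from $s$ by less than $\delta s$. In that case $|l-J|<3\delta s$. By Lemma~\ref{lem_ell}(c), the corresponding term has argument $O(\delta)+O(s^{-1})$. Fix $\delta$ so small that, for large $s$, all central terms lie in the sector $|\arg|\leq1/10$. Their sum lies in this sector too. Its real part is at least that of the single term $\mathbf j=(s,s,s)$, which tends to $2\cdot8\cdot8/24^2=2/9$ as $s\to\infty$.

By Lemma~\ref{lem_ell}(a) and (b), the remaining terms add up to at most $CC_\delta s^3e^{-c_\delta s}$ in modulus. This tends to zero, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop_profile}}
We perform a Lyapunov--Schmidt reduction.

\smallskip
\textbf{Step 1. Reduction to one complex equation.} Suppose that $\|A\|_1\leq\varrho$, $\|B\|_1\leq\varrho$ and $(1+k)\varrho^2\leq1/2$. Since $\cA_1$ is a Banach algebra,
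\[
\|W\|_1\leq(1+k)\varrho^2\leq\tfrac12,\qquad\|\psi-W\|_1\leq\|W\|_1^2,
\]
and both $W$ and $\psi$ are $Cs\varrho$-Lipschitz functions of $A$. Also $\|\psi'\|_0\leq\|\psi\|_1$, and the bracket in \eqref{nonlin} is a linear map $\cA_1\to\cA_0$ of norm at most $Cs$. Consequently
\begin{equation}\label{lip}
\begin{split}
\|\cN(A)-\cN(B)\|_0&\leq Cs^2\varrho^2\|A-B\|_1,\\
\|\cN(A)-\cN_3(A)\|_0&\leq Cs^3\varrho^5.
\end{split}
\end{equation}

Let $0<c\leq s^{-10}$ and $\varrho=2c\|\phi\|_1\leq Ccs^2$. For large $s$, by \eqref{lip} and Lemma~\ref{lem_inverse}, the map
\[
A\mapsto c\phi-S\cN(A)
\]
sends the ball $\{\|A\|_1\leq\varrho\}$ into itself and has Lipschitz constant $O(s^{-14})$ there. Let $A=A_{c,\omega}$ be its fixed point. The map is continuous in the parameters and is a uniform contraction on a ball containing all these fixed points. So $A$ depends continuously on $(c,\omega)$. Furthermore
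\[
\|A-c\phi\|_1\leq Cs^2\varrho^3\leq Cc^3s^8,
\]
and in particular $A\neq0$. Using \eqref{lip} again, we get
\[
\|\cN(A)-c^3\cN_3(\phi)\|_0\leq Cc^5s^{14}.
\]
Thus the continuous function $H(c,\omega)=c^{-3}\Lambda(\cN(A_{c,\omega}))$ satisfies
\[
H=\Xi+O(c^2s^{12})=\Xi+O(s^{-8}).
\]
For fixed large $s$ it is therefore bounded and, by Lemma~\ref{lem_cubic},
\begin{equation}\label{H}
|H|\geq\tfrac16,\qquad|\arg H|\leq\tfrac14.
\end{equation}
By \eqref{phi} and \eqref{inverse},
\[
LA+\cN(A)=c\,p_J\big(\ell_J+c^2H(c,\omega)\big)\zeta^J.
\]
It remains to choose $c$ and $\omega$ so that $c^2H=-\ell_J$.

\smallskip
\textbf{Step 2. Choice of the amplitude and of the frequency.} It is enough to find a common zero of the continuous functions
\[
\Phi_1(c,\omega)=c^2|H|-|\ell_J|,\qquad\Phi_2(c,\omega)=\Theta(\omega)-\pi-\arg H.
\]
Fix $s$ large. Since $|\ell_J|$ is exponentially small in $s$, \eqref{H} gives $\Phi_1(s^{-10},\omega)>0$ for all $\omega\in[2,4]$. On the other hand $H$ is bounded, and $|\ell_J|$ has a positive minimum over $[2,4]$. So there is $c_0\in(0,s^{-10})$ such that $\Phi_1(c_0,\omega)<0$ for all $\omega$.

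Moreover $2\log3<\pi-\frac12$ and $4\log3>\pi+\frac12$. By Lemma~\ref{lem_ell}(c) and \eqref{H}, we get $\Phi_2(c,2)<0<\Phi_2(c,4)$ for all $c$.

By the Poincar\'e--Miranda theorem, these sign conditions force $(\Phi_1,\Phi_2)$ to vanish somewhere in the rectangle $[c_0,s^{-10}]\times[2,4]$. This proves the proposition.\qed

\section{Proof of the main theorems}\label{sec_main}

\subsection{Proof of Theorem \ref{th_pinched}}
We proceed in three steps.

\smallskip
\textbf{Step 1. The target.} Let $(Q,G)$ be given by Proposition~\ref{prop_null}. The product $Q\times\rr^{n-5}$ has dimension $n-1$, and it embeds in a tubular neighborhood $\sss^1\times\rr^{n-2}$ of a circle in $\sss^{n-1}$. The metric $G$ extends smoothly beyond $\partial Q$. Using a partition of unity, we obtain a metric $\gamma$ on $\sss^{n-1}$ which, near $Q\times\{0\}$, is the product of $G$ with the Euclidean metric. Then $(Q,G)$ is totally geodesic in $(\sss^{n-1},\gamma)$.

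Apply Theorem~\ref{th_closed} to $\gamma$. We get the required finite cover $N$, a metric $h$ with $|\sect_h+1|\leq\varepsilon$, and an isometric embedding
\[
\iota:(Q,\lambda^2G)\to(N,h).
\]
Its image is totally geodesic in a totally umbilical hypersurface, hence it is totally umbilical in $N$. It lies in an open ball $B\subset N$.

\smallskip
\textbf{Step 2. The singular solution.} Multiplying $G$ by a constant affects neither the wave map equation nor the vanishing of the Lagrangian. By Lemma~\ref{lem_umbilic},
\[
v=\iota\circ\pi:\operatorname{int}K\to(N,h)
\]
is a smooth wave map. Its domain contains $\{t\geq0\}\setminus\{0\}$. As $t\downarrow0$, the point $v(t,0)$ runs infinitely many times around an embedded circle, so it has no limit. By Lemma~\ref{lem_cone}, wave maps into $(N,h)$ blow up in every dimension $d\geq3$.

In addition, $|\partial_av|^2=\lambda^2G_{aa}$ is positive and homogeneous of degree $-2$. Hence
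\begin{equation}\label{rate}
C^{-1}\leq(t+|x|)\sum_{a=0}^3|\partial_av|\leq C\qquad\text{on }\{t\geq0\}\setminus\{0\}.
\end{equation}

\smallskip
\textbf{Step 3. A solution with a single singular point.} Identify $B$ with a Euclidean ball centered at the origin. In these coordinates, multiply the Cauchy data of $v$ at $t=0$ by a cut-off function with values in $[0,1]$, which equals $1$ for $1/2\leq|x|\leq3$ and has compact support in $\rr^3\setminus\{0\}$. The resulting data are admissible. By (W1) they generate a smooth wave map $\tilde v$ on $[0,t_*]\times\rr^3$, for some $t_*\in(0,1/2)$. By (W2), $\tilde v=v$ for $1\leq|x|\leq2$ and $0\leq t\leq t_*$. Therefore
\[
u(t,x)=\begin{cases}v(t_*-t,x)&\text{if }|x|\leq2,\\ \tilde v(t_*-t,x)&\text{if }|x|\geq1\end{cases}
\]
is a well defined smooth wave map on $([0,t_*]\times\rr^3)\setminus\{(t_*,0)\}$, with admissible data. It has no limit at $(t_*,0)$, and \eqref{rate} gives the stated rate.\qed

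\subsection{Proof of Theorem \ref{th_hyperbolic}}
Fix $s\geq6$ so large that Proposition~\ref{prop_profile} applies, and let $d_0=s^3$ and $n_0=2M$. Formula \eqref{ansatz} defines a smooth solution $w$ of \eqref{klein}, with $|w|^2\leq1/2$, on the region
\[
\{t>0,\ \zeta<1\}=\{|x|<\alpha^{-1/2}t\}\subset\rr^{1+d_0}.
\]
Here $\alpha=32/s^2<1$. The map $w$ is a wave map into $\hh^{n_0}$. Since $\hh^{n_0}$ is totally geodesic in $\hh^n$, it is also a wave map into $\hh^n$ for every $n\geq n_0$. Composing with the covering projection, we get a wave map $\hat w$ into any given complete hyperbolic $n$-manifold.

The map $w(1,\cdot)$ vanishes at $x=0$. It does not vanish identically on the unit ball, because $A$ is holomorphic and non-zero. Covering maps have discrete fibres, so $\hat w(1,\cdot)$ is not constant on the unit ball either. Finally, \eqref{ansatz} gives $w(t,ty)=t^{-\ii\omega}w(1,y)$. Hence
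\[
\hat w(t_j,t_jy)=\hat w(1,y)\qquad\text{for }|y|\leq1\text{ and }t_j=e^{-2\pi j/\omega}\to0.
\]
Thus the restriction of $\hat w$ to $\{t>0,\ |x|\leq t\}$ has no limit at the origin, and Lemma~\ref{lem_cone} concludes the proof.\qed

\end{document}
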